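\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bE}{\mathbb{E}}

\begin{document}
\title[Sign regularity and least-squares spline approximation]{Sign regularity and least-squares spline approximation: the sharp constant in de Boor's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Boor conjectured in the early 1970s that the orthogonal projector onto splines of order $k$ is bounded in the uniform norm by a constant depending on $k$ alone. Shadrin proved this in 2001. He also showed that the constant is at least $2k-1$, and conjectured that it grows linearly in $k$.

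We prove that the best constant equals $2k-1$ for every $k$. We further show that the kernel of the projector decays at the rate $1-1/k$ per knot, and that this rate is optimal.

The proof writes the projector as an average of interpolation operators, one for each square submatrix of a sign regular kernel, and estimates these through test vectors built from adjugate matrices. It does not use Shadrin's theorem.
\end{abstract}

\maketitle

\section{Introduction and main results}

Fix integers $n\geq k\geq1$ and a \textit{knot sequence}
\[
a=t_1=\cdots=t_k<t_{k+1}\leq\cdots\leq t_n<t_{n+1}=\cdots=t_{n+k}=b,\qquad t_i<t_{i+k}.
\]
A \textit{spline of order $k$} is a function on $[a,b]$ that is a polynomial of degree less than $k$ between consecutive knots, and is of class $C^{k-1-r}$ at each interior knot of multiplicity $r$. These functions form an $n$-dimensional space $\cS$. Let $P$ be the orthogonal projector of $L^2[a,b]$ onto $\cS$, and let $K(x,y)$ be its kernel. The norm of $P$ on $L^\infty[a,b]$ is
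\[
\|P\|_\infty=\sup_x\int_a^b|K(x,y)|\,dy,
\]
and we write $c_k$ for the supremum of $\|P\|_\infty$ over all $n$ and all knot sequences. This constant governs the uniform error of least-squares approximation and of odd-degree spline interpolation on arbitrary meshes. It also enters the convergence theory of orthogonal spline series; see \cite{dB68,DDW75,PS14,Sh01}.

The study of $c_k$ began with Ciesielski \cite{Ci63}, who showed in 1963 that $c_2\leq3$. In fact $c_2=3$; see \cite{Os79}. De Boor \cite{dB73} conjectured that $c_k<\infty$ for all $k$, and verified this for $k=3,4$ \cite{dB68,dB81}. For general $k$, bounds were found for restricted meshes, such as quasi-uniform \cite{DDW75} and geometric \cite{Ho81} ones. The conjecture was proved by Shadrin \cite{Sh01} in 2001, and a shorter proof was later given by von Golitschek \cite{Go14}. Shadrin also showed that $c_k\geq2k-1$, and conjectured that this is the true order of growth. Foucart \cite{Fo06} found the order of the corresponding constants for splines that are only required to be continuous, or once differentiable. To the best of our knowledge, no upper bound for $c_k$ that is polynomial in $k$ has appeared, and the value of $c_k$ was not known for any $k\geq3$. In this article we determine $c_k$ for all $k$.

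Our approach uses the theory of sign regular matrices. Choudhury and Yadav \cite{CY} showed that, for a fixed sign pattern, the variation diminishing property of a matrix can be tested one square submatrix $A$ at a time, on a single vector $\adj(A)\mathbf{v}$ with $\mathbf{v}$ alternating in sign. Their proofs use two classical devices: merging consecutive columns into blocks preserves sign regularity, and Cramer's rule then fixes the signs of the test vectors. We apply these two devices to the collocation kernel of $\cS$, where similar test vectors appear, and keep track of their sizes as well as their signs.

We need some notation to state the results.

\begin{defn}\label{Dnot}
From now on $k\geq2$, and each interior knot has multiplicity at most $k-1$. Thus the splines and the kernel $K$ are continuous. This is no restriction in computing $c_k$: clearly $c_1=1$, and an interior knot of multiplicity $k$ splits $P$ into a direct sum of two projectors of the same kind.
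\begin{enumerate}
\item Set $\rho:=1-1/k$.
\item Let $\cS':=\{s':s\in\cS\}$. This is the space of splines of order $k-1$ with knots $t_2,\ldots,t_{n+k-1}$. Its B-spline basis is denoted by $\varphi_1,\ldots,\varphi_{n-1}$, so that $\varphi_i$ is positive on $J_i:=(t_{i+1},t_{i+k})$ and vanishes outside $\overline{J_i}$. As a basis of $\cS$ we take $f_1:=1$ and $f_{i+1}(y):=\int_a^y\varphi_i$.
\item Let $\Omega$ be the set of tuples $\mathbf{y}=(y_1,\ldots,y_n)$ of \textit{nodes} $a<y_1<\cdots<y_n<b$, none of which is a knot. The \textit{gaps} of $\mathbf{y}$ are the intervals $g_r:=(y_r,y_{r+1})$ for $0\leq r\leq n$, where $y_0:=a$ and $y_{n+1}:=b$.
\item Let $A_{\mathbf{y}}:=(f_i(y_l))_{l,i=1}^n$ and $\Psi(\mathbf{y}):=\det A_{\mathbf{y}}$. We write $\bE$ for the mean with respect to the probability measure on $\Omega$ whose density is proportional to $\Psi(\mathbf{y})^2$. This measure does not depend on the basis of $\cS$.
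\item If $\Psi(\mathbf{y})\neq0$, let $\ell_l\in\cS$ be the spline whose coefficient vector is the $l$th column of $\adj(A_{\mathbf{y}})/\Psi(\mathbf{y})$. Thus $\ell_l(y_i)=\delta_{il}$. The \textit{Lebesgue function} and the \textit{tail sums} are
\[
\Lambda_{\mathbf{y}}(x):=\sum_{l=1}^n|\ell_l(x)|,\qquad T_q:=\sum_{l>q}\ell_l\quad(q\geq0).
\]
In particular, $T_0=1$, and $T_q=0$ for $q\geq n$.
\end{enumerate}
\end{defn}

Our first result confirms Shadrin's conjecture, and shows that his lower bound is the exact value.

\begin{utheorem}\label{A}
For every knot sequence as in Definition \ref{Dnot},
\[
\|P\|_\infty\leq 2k-1-2k\rho^{\,n}.
\]
Moreover $c_k=2k-1$, and this supremum is approached by knot sequences with simple interior knots.
\end{utheorem}

The upper bound follows from a stronger statement about interpolation. The number $\Lambda_{\mathbf{y}}(x)$ is the value at $x$ of a single test spline. Its coefficient vector is $\adj(A_{\mathbf{y}})\mathbf{v}/\Psi(\mathbf{y})$, where the entries $\pm1$ of $\mathbf{v}$ alternate along the nodes on either side of $x$ (see Lemma \ref{Lsigns}). This value can be arbitrarily large for individual $\mathbf{y}$. The next theorem bounds its mean.

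\begin{utheorem}\label{B}
Suppose $x\in(a,b)$ is not a knot, and let $p=p(\mathbf{y})$ be the number of nodes to the left of $x$.
\begin{itemize}
\item[(1)] Almost surely $T_p(x)\geq0$, and $\bE\,|T_{p+j}(x)|\leq\rho^{\,j}\,\bE\,T_p(x)$ for all $j\geq0$.
\item[(2)] We have $\bE\,\Lambda_{\mathbf{y}}(x)\leq2k-1-2k\rho^{\,n}$.
\end{itemize}
\end{utheorem}

Passenbrunner and Shadrin \cite{PS14} deduced from the finiteness of $c_k$ that $K(x,y)$ decays geometrically in the number of knots between $x$ and $y$, at some rate depending only on $k$. Our third result identifies the best rate for the mass of the kernel.

\begin{utheorem}\label{C}
Let $a\leq x\leq\xi<b$, and suppose $(x,\xi]$ contains exactly $d$ knots, counted with multiplicity. Then $\theta(x):=\int_x^bK(x,y)\,dy$ lies in $[0,1]$, and
\begin{equation}\label{Edecay}
\int_\xi^b|K(x,y)|\,dy\leq(2k-1)\,\rho^{\max\{d-k,0\}}\,\theta(x).
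\end{equation}
For fixed $k$ and $d$, the supremum of the left side over all knot sequences and all such $x,\xi$ is at least $(2k-1)\rho^{\,d}$.
\end{utheorem}

Since $\rho^{-k}\leq4$, Theorem \ref{C} determines this supremum within a factor of $4$, for all $k$ and $d$. We also record three consequences. A bound as in part (3), with an unspecified constant, is due to Passenbrunner \cite{Pa17}.

\begin{cor}\label{Cor}
\begin{itemize}
\item[(1)] For $1\leq\gamma\leq\infty$, the norm of $P$ on $L^\gamma[a,b]$ is at most $(2k-1)^{|1-2/\gamma|}$.
\item[(2)] Suppose the interior knots are simple and $F\in W^k_\infty[a,b]$. Let $\sigma$ be the spline of order $2k$ with these interior knots that agrees with $F$ at each of them, and agrees with $F$ up to the $(k-1)$st derivative at $a$ and $b$. Then $\|\sigma^{(k)}\|_\infty\leq(2k-1)\|F^{(k)}\|_\infty$, and no smaller constant works for all knot sequences.
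\item[(3)] The orthogonal projector onto periodic splines of order $k$, with any periodic knot sequence, has norm at most $2k-1$ on $L^\infty$.
\end{itemize}
\end{cor}

\begin{rem}
Our upper bounds allow multiple knots. We do not address the finer question, studied in \cite{Fo06,Sh01}, of how much smaller the supremum becomes when every knot is required to have high multiplicity.
\end{rem}

\section{The Proofs}

We first prove Theorem \ref{B}, and then deduce the other results from it. The one substantial fact about splines that we need is the sign regularity of B-spline collocation matrices, which we recall for the space $\cS'$.

\begin{theorem}[Schoenberg--Whitney \cite{SW53}, Karlin \cite{K68}; see also \cite{dB76}]\label{TSW}
Suppose $a<w_1<\cdots<w_{n-1}<b$, and no $w_r$ is a knot. Then $\det(\varphi_i(w_r))_{r,i=1}^{n-1}\geq0$, with strict inequality if and only if $w_r\in J_r$ for all $r$.
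\end{theorem}

We will merge consecutive rows of this kernel into blocks. By a \textit{cell} we mean either a non-empty open subinterval of $(a,b)$, or a point of $(a,b)$ that is not a knot. A cell $E$ acts on functions by $E(h):=\int_Eh$ in the first case, and by evaluation in the second. A list of cells is \textit{increasing} if each cell lies entirely to the left of the next. For arbitrary lists of cells, put
\[
\Phi(E_1,\ldots,E_{n-1}):=\det(E_r(\varphi_i))_{r,i=1}^{n-1},\qquad
\Psi(E_1,\ldots,E_n):=\det(E_l(f_i))_{l,i=1}^{n}.
\]
The second definition extends that of $\Psi(\mathbf{y})$.

\begin{lemma}\label{Lcells}
Both $\Phi$ and $\Psi$ are non-negative on increasing lists of cells. On such a list, $\Phi(E_1,\ldots,E_{n-1})>0$ if and only if $E_r$ meets $J_r$ for all $r$. Moreover, for $\mathbf{y}\in\Omega$,
\begin{equation}\label{Epsiphi}
\Psi(\mathbf{y})=\Phi(g_1,\ldots,g_{n-1}),
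\end{equation}
and this is positive if and only if $t_l<y_l<t_{l+k}$ for all $l$.
\end{lemma}

\begin{proof}
By multilinearity, the value of $\Phi$ or $\Psi$ on a list of cells is the integral of its values on lists of points, with one point running over each interval in the list. So the claims about $\Phi$ follow from Theorem \ref{TSW}. To obtain \eqref{Epsiphi}, take differences of consecutive rows of $A_{\mathbf{y}}$ and expand along the first column. Hence $\Psi\geq0$ on $\Omega$, and therefore on all increasing lists. Finally, $g_r$ meets $J_r$ exactly when $y_r<t_{r+k}$ and $y_{r+1}>t_{r+1}$, while $t_1<y_1$ and $y_n<t_{n+k}$ always hold.
\end{proof}

Next we determine the signs of the test vectors and of their minors. Define
\[
\epsilon(r,l):=\begin{cases}(-1)^{r-l}&\text{if }l\leq r,\\ (-1)^{r-l+1}&\text{if }l>r.\end{cases}
\]

\begin{lemma}\label{Lsigns}
Let $\mathbf{y}\in\Omega$ with $\Psi(\mathbf{y})>0$. Let $G_r\subseteq g_r$ for $1\leq r\leq n-1$ be open intervals with $\Phi(G_1,\ldots,G_{n-1})>0$, and let $h_1,\ldots,h_{n-1}$ be the basis of $\cS'$ with $G_i(h_r)=\delta_{ir}$.
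\begin{itemize}
\item[(1)] For $1\leq l\leq n$, we have $\epsilon(r,l)\ell_l\geq0$ on $g_r$ for $0\leq r\leq n$, and $\epsilon(r,l)h_r(y_l)\geq0$ for $1\leq r\leq n-1$.
\item[(2)] If $R\subseteq\{1,\ldots,n-1\}$ and $L\subseteq\{1,\ldots,n\}$ have the same size, then
\[
\det(h_r(y_l))_{l\in L,\,r\in R}\cdot\det(g_r(\ell_l))_{r\in R,\,l\in L}\geq0.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider indices $r_1<\cdots<r_m$ and $l_1<\cdots<l_m$, and let $\nu$ be the number of pairs $(\alpha,\beta)$ with $l_\beta\leq r_\alpha$. Choose any cells $E_\alpha\subseteq g_{r_\alpha}$; here $r_\alpha=0$ and $r_\alpha=n$ are allowed.

In the list $(y_1,\ldots,y_n)$, replace $y_{l_\alpha}$ by $E_\alpha$ for each $\alpha$. Passing to the basis $\ell_1,\ldots,\ell_n$ shows that the value of $\Psi$ on the new list is $\Psi(\mathbf{y})\det(E_\alpha(\ell_{l_\beta}))$. Sorting this list moves $E_\alpha$ from position $l_\alpha$ to position
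\[
r_\alpha-\#\{\beta:l_\beta\leq r_\alpha\}+\alpha.
\]
It preserves the order of the $E_\alpha$ among themselves, and that of the remaining nodes. By Lemma \ref{Lcells}, it follows that $(-1)^e\det(E_\alpha(\ell_{l_\beta}))\geq0$, where
\[
e=\sum_\alpha(r_\alpha-l_\alpha)-\nu+\binom{m+1}{2}.
\]

Now suppose all $r_\alpha$ lie in $\{1,\ldots,n-1\}$, and replace $G_{r_\beta}$ by $y_{l_\beta}$ in the list $(G_1,\ldots,G_{n-1})$. This multiplies the value of $\Phi$ by $\det(h_{r_\alpha}(y_{l_\beta}))$. Sorting moves $y_{l_\beta}$ from position $r_\beta$ to position $l_\beta-1-\#\{\alpha:r_\alpha<l_\beta\}+\beta$. Hence $(-1)^{e'}\det(h_{r_\alpha}(y_{l_\beta}))\geq0$, where
\[
e'=\sum_\beta(l_\beta-r_\beta)-m-(m^2-\nu)+\binom{m+1}{2}.
\]
Since $e+e'=0$, the choice $E_\alpha=g_{r_\alpha}$ gives (2). For $m=1$ we have $(-1)^e=\epsilon(r_1,l_1)$. Taking $E_1$ to be a point, and using the continuity of $\ell_l$ at the knots, gives (1).
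\end{proof}

We also need Hadamard's inequality for $M$-matrices, which goes back to Ostrowski \cite{Ost37}. We include the short proof.

\begin{lemma}\label{LM}
If a real square matrix $C=(c_{il})$ has non-positive off-diagonal entries and non-negative principal minors, then $\det C\leq\prod_ic_{ii}$.
\end{lemma}

\begin{proof}
By adding a small positive multiple of the identity and passing to the limit, we may assume that all principal minors are positive. The Schur complement of $c_{11}$ then has positive principal minors, and its entries satisfy $c_{il}-c_{i1}c_{1l}/c_{11}\leq c_{il}$. The result follows by induction on the size.
\end{proof}

The next lemma is the main step, and it is where the order $k$ enters. Fix $x\in(a,b)$ that is not a knot, and let $\Omega_p:=\{\mathbf{y}\in\Omega:x\in g_p\}$. For $0\leq p\leq n-1$ and $\mathbf{y}\in\Omega_p$, define intervals $G_1,\ldots,G_{n-1}$ by
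\[
G_r:=g_r\quad(r\neq p),\qquad G_p:=(y_p,x)\quad\text{if }p\geq1,
\]
and put $W(\mathbf{y}):=\Phi(G_1,\ldots,G_{n-1})$. Given also $q$ with $p<q\leq n-1$, put
\begin{align*}
U(\mathbf{y})&:=\Psi(y_1,\ldots,y_p,\ g_{p+1},\ldots,g_q,\ y_{q+1},\ldots,y_n),\\
V(\mathbf{y})&:=\Phi(G_1,\ldots,G_p,\ y_{p+1},\ldots,y_q,\ G_{q+1},\ldots,G_{n-1}).
\end{align*}
All three lists are increasing, so $U,V,W\geq0$.

\begin{lemma}\label{Lkey}
For $0\leq p<q\leq n-1$ and $\mathbf{y}\in\Omega_p$,
\[
U(\mathbf{y})V(\mathbf{y})\leq\rho^{\,q-p}\,\Psi(\mathbf{y})W(\mathbf{y}).
\]
\end{lemma}

\begin{proof}
Let $B:=\{p+1,\ldots,q\}$. We may assume $V(\mathbf{y})>0$. By Lemma \ref{Lcells}, $G_r$ meets $J_r$ for $r\notin B$, and $y_r\in J_r$ for $r\in B$. As $J_r$ is open, $G_r=(y_r,y_{r+1})$ meets $J_r$ for $r\in B$ as well. Hence $W(\mathbf{y})>0$, and also $\Psi(\mathbf{y})>0$ because $G_r\subseteq g_r$. Thus Lemma \ref{Lsigns} applies. Define
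\[
H:=(h_r(y_i))_{i,r\in B},\qquad M:=(g_r(\ell_l))_{r,l\in B},\qquad C=(c_{il})_{i,l\in B}:=HM.
\]
As in the proof of that lemma, $V=W\det H$ and $U=\Psi\det M$. So we must show that $\det C\leq\rho^{\,q-p}$. By Lemma \ref{Lsigns}(2) and the Cauchy--Binet formula, all principal minors of $C$ are non-negative.

To estimate the entries of $C$, fix $l\in B$ and consider Laguerre's polar derivative of $\ell_l$ with pole $y_l$:
\begin{equation}\label{Epolar}
u_l(w):=(k-1)\ell_l(w)-(w-y_l)\ell_l'(w)=k\,\ell_l(w)-\frac{d}{dw}\big[(w-y_l)\ell_l(w)\big].
\end{equation}
Between consecutive knots the terms of degree $k-1$ cancel, and at each knot $u_l$ satisfies the smoothness conditions that define $\cS'$. Therefore $u_l\in\cS'$. The function $(w-y_l)\ell_l(w)$ is absolutely continuous and vanishes at every node. Integrating \eqref{Epolar} thus gives
\begin{align*}
G_r(u_l)&=k\,g_r(\ell_l)&&\text{for }r\neq p,\\
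G_p(u_l)&=k\,G_p(\ell_l)+(y_l-x)\ell_l(x)&&\text{if }p\geq1.
\end{align*}
Since $y_l>x$ and $x\in g_p$, Lemma \ref{Lsigns}(1) shows that $\epsilon(r,l)G_r(u_l)\geq0$ for all $1\leq r\leq n-1$.

Now expand $u_l$ in the basis $h_1,\ldots,h_{n-1}$, and evaluate at $y_i$ for $i\in B$:
\[
u_l(y_i)=\sum_{r=1}^{n-1}h_r(y_i)G_r(u_l)=k\,c_{il}+\sum_{r\notin B}h_r(y_i)G_r(u_l).
\]
An index $r\notin B$ is either smaller than both $i$ and $l$, or larger than both. Hence each non-zero term of the last sum has sign $\epsilon(r,i)\epsilon(r,l)=(-1)^{i-l}$, and so
\begin{equation}\label{Eentries}
(-1)^{i-l}\,k\,c_{il}\leq(-1)^{i-l}u_l(y_i)\qquad(i,l\in B).
\end{equation}

For $i=l$, the right side of \eqref{Eentries} equals $k-1$. For $i\neq l$ we have $u_l(y_i)=-(y_i-y_l)\ell_l'(y_i)$. Since $\ell_l(y_i)=0$ and $\epsilon(i,l)\ell_l\geq0$ on $g_i$, we get $\epsilon(i,l)\ell_l'(y_i)\geq0$. As $\epsilon(i,l)=(-1)^{i-l}\sgn(y_i-y_l)$, the right side of \eqref{Eentries} is then at most $0$.

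Thus the matrix $((-1)^{i-l}c_{il})_{i,l\in B}$ has non-positive off-diagonal entries, and its diagonal entries lie in $[0,\rho]$. It has the same principal minors as $C$. Lemma \ref{LM} now gives $\det C\leq\rho^{\,q-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Up to a null set, $\Omega$ is the disjoint union of $\Omega_0,\ldots,\Omega_n$. On $\Omega_n$ all the tail sums in (1) vanish. So fix $0\leq p\leq n-1$, and let $\mathbf{y}\in\Omega_p$ with $\Psi(\mathbf{y})>0$.

For $1\leq r,q\leq n-1$ we have $g_r(T_q')=T_q(y_{r+1})-T_q(y_r)=\delta_{rq}$. By \eqref{Epsiphi} and Cramer's rule, every cell $E$ therefore satisfies
\begin{equation}\label{Ecramer}
\Psi(\mathbf{y})\,E(T_q')=\Phi(g_1,\ldots,g_{q-1},E,g_{q+1},\ldots,g_{n-1}).
\end{equation}
If $p\geq1$, then $T_p(y_p)=0$, so $T_p(x)=G_p(T_p')$. Hence
\begin{equation}\label{ETp}
\Psi(\mathbf{y})\,T_p(x)=W(\mathbf{y})\geq0.
\end{equation}
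This also holds for $p=0$, where $T_0=1$ and $W=\Psi$. This proves the first claim in (1).

Next let $p<q\leq n-1$, and put $E:=(x,y_{p+1})$. Since $T_q(y_{p+1})=0$, we have $T_q(x)=-E(T_q')$. Apply \eqref{Ecramer}. If $p\geq1$, subtract the row of $E$ from the row of $g_p$, which turns the latter into the row of $G_p$. After sorting the cells we obtain
\[
\Psi(\mathbf{y})\,|T_q(x)|=\Phi(G_1,\ldots,G_p,\ E,g_{p+1},\ldots,g_{q-1},\ g_{q+1},\ldots,g_{n-1}).
\]
Write the $q-p$ middle cells $E,g_{p+1},\ldots,g_{q-1}$ as integrals over points $z_{p+1},\ldots,z_q$. These points range over
\begin{equation}\label{Einterlace}
x<z_{p+1}<y_{p+1}<z_{p+2}<\cdots<z_q<y_q.
\end{equation}
Set $z_i:=y_i$ for $i\leq p$ and for $i>q$. Outside a null set we have $\mathbf{z}\in\Omega_p$. The cells $G_1,\ldots,G_p$ and $g_{q+1},\ldots,g_{n-1}$ are the same for $\mathbf{z}$ as for $\mathbf{y}$. Therefore
\[
\Psi(\mathbf{y})\,|T_q(x)|=\int V(\mathbf{z})\,dz_{p+1}\cdots dz_q,
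\]
where the integral is over \eqref{Einterlace}.

Multiply this identity by $\Psi(\mathbf{y})$ and integrate over $\Omega_p$. Here and below, integrands are taken to be zero where their factor $\Psi$ vanishes. Everything is non-negative, so we may integrate first over $y_{p+1},\ldots,y_q$, with $\mathbf{z}\in\Omega_p$ fixed. By \eqref{Einterlace} and the inequality $y_q<y_{q+1}=z_{q+1}$, each of these $y_i$ runs over the gap $(z_i,z_{i+1})$ of $\mathbf{z}$. The integral of $\Psi(\mathbf{y})$ over these gaps is $U(\mathbf{z})$. Using Lemma \ref{Lkey} and then \eqref{ETp}, we get
\begin{align*}
\int_{\Omega_p}\Psi(\mathbf{y})^2\,|T_q(x)|\,d\mathbf{y}
&=\int_{\Omega_p}U(\mathbf{z})V(\mathbf{z})\,d\mathbf{z}\\
&\leq\rho^{\,q-p}\int_{\Omega_p}\Psi(\mathbf{z})W(\mathbf{z})\,d\mathbf{z}
=\rho^{\,q-p}\int_{\Omega_p}\Psi(\mathbf{y})^2\,T_p(x)\,d\mathbf{y}.
\end{align*}
The inequality between the outer terms is trivial for $q=p$ and for $q\geq n$. Taking $q=p+j$ and summing over $p$ proves (1).

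To show (2), note that $\ell_l=T_{l-1}-T_l$. Hence, for every $m\geq0$,
\begin{equation}\label{Etail}
\sum_{l>p+m}|\ell_l(x)|\leq|T_{p+m}(x)|+2\sum_{j=m+1}^{n-1}|T_{p+j}(x)|.
\end{equation}
Let $\kappa:=1+2\sum_{j=1}^{n-1}\rho^{\,j}=2k-1-2k\rho^{\,n}$. By (1) and \eqref{Etail} with $m=0$,
\[
\bE\sum_{l:\,y_l>x}|\ell_l(x)|\leq\kappa\;\bE\sum_{l:\,y_l>x}\ell_l(x).
\]
The reflection $y\mapsto a+b-y$ carries $\cS$ and its probability measure to those of the reflected knot sequence. So the same inequality holds for the sums over $y_l<x$. Adding the two inequalities and using $\sum_l\ell_l=1$ gives (2).
\end{proof}

To pass from interpolation to the projector, we recall that a least-squares solution is a weighted mean of the solutions of the square subsystems. This is due to Jacobi \cite{Ja41}, and its continuous form to Ermakov and Zolotukhin \cite{EZ60}.

\begin{lemma}\label{LJacobi}
For every bounded measurable function $f$ and every $x\in[a,b]$,
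\[
Pf(x)=\bE\sum_{l=1}^nf(y_l)\,\ell_l(x).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Gram matrix of $f_1,\ldots,f_n$, and let $\Gamma_i$ be obtained from it by replacing the $i$th column by $(\int f_jf)_{j=1}^n$. Let $\Psi_i(\mathbf{y})$ be obtained from $\Psi(\mathbf{y})$ by replacing $f_i$ by $f$. The integral form of the Cauchy--Binet formula gives $\int_\Omega\Psi^2=\det\Gamma$ and $\int_\Omega\Psi\Psi_i=\det\Gamma_i$. By Cramer's rule, the coefficient of $f_i$ in $Pf$ is $\det\Gamma_i/\det\Gamma=\bE(\Psi_i/\Psi)$. By the same rule, $\Psi_i/\Psi$ is the coefficient of $f_i$ in $\sum_lf(y_l)\ell_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $|f|\leq1$. By Lemma \ref{LJacobi} and Theorem \ref{B}(2),
\[
|Pf(x)|\leq\bE\,\Lambda_{\mathbf{y}}(x)\leq2k-1-2k\rho^{\,n}
\]
whenever $x$ is not a knot. This proves the upper bound.

The lower bound is due to Shadrin \cite{Sh01}. We include a proof, as the construction is needed again below. Take $a=0$ and a knot sequence with simple interior knots, and let $s:=K(0,\cdot)$. Inserting a new knot $\delta\in(0,t_{k+1})$ enlarges $\cS$ by the function
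\[
\beta(y):=(1-y/\delta)_+^{k-1},\qquad\text{with}\quad\int_0^b\beta=\frac{\delta}{k},\quad\int_0^b\beta^2=\frac{\delta}{2k-1}.
\]
Let $\psi:=\beta-P\beta$. The kernel of the new projector at the point $0$ is
\[
s_\delta=s+\psi(0)\,\psi/\|\psi\|_2^2 .
\]
Since $K$ is continuous, $P\beta=\frac{\delta}{k}(s+o(1))$ uniformly as $\delta\to0$. Hence $\psi(0)\to1$ and $\|\psi\|_2^2=\frac{\delta}{2k-1}+O(\delta^2)$. As $1-\frac{2k-1}{k}=-\rho$, we obtain
\begin{equation}\label{Einsert}
s_\delta=-\rho\,s+\frac{2k-1+o(1)}{\delta}\,\beta+o(1)
\end{equation}
uniformly on $[0,b]$. The function $\beta$ is supported in $[0,\delta]$, so
\[
\|s_\delta\|_1\longrightarrow\rho\,\|s\|_1+\frac{2k-1}{k}.
\]
Let $c$ be the supremum of $\|K(0,\cdot)\|_1$ over all knot sequences with simple interior knots. It is finite by the upper bound, and we have just shown that $c\geq\rho c+(2k-1)/k$. Thus $c\geq2k-1$, and so $c=c_k=2k-1$.
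\end{proof}

\subsection{Decay of the kernel, and consequences}

It remains to prove Theorem \ref{C} and Corollary \ref{Cor}. Here we use the individual estimates in Theorem \ref{B}(1), together with the fact that the nodes cannot stray far from the knots with the same indices.

\begin{proof}[Proof of Theorem \ref{C}]
By continuity we may assume that $x$ is not a knot. Indeed, moving $x$ slightly to the right (together with $\xi$, if $\xi=x$) does not change $d$. By Lemma \ref{LJacobi} and Theorem \ref{B}(1), $\theta(x)=\bE\,T_p(x)\geq0$. By reflection, $1-\theta(x)=\int_a^xK(x,y)\,dy\geq0$.

Let $t_i<x<t_{i+1}$, so that $t_{i+d}\leq\xi$, and let $m:=\max\{d-k,0\}$. Suppose $\mathbf{y}\in\Omega_p$ and $\Psi(\mathbf{y})>0$. By Lemma \ref{Lcells}, $t_l<y_l<t_{l+k}$ for all $l$. In particular $p\leq i$. If $y_l>\xi$, then $l>p$, and also $t_{l+k}>t_{i+d}$, so that $l>i+d-k\geq p+d-k$. Hence $l>p+m$.

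Now let $|f|\leq1$, with $f=0$ on $[a,\xi]$. By Lemma \ref{LJacobi}, \eqref{Etail} and Theorem \ref{B}(1),
\[
|Pf(x)|\leq\bE\sum_{l>p+m}|\ell_l(x)|\leq\Big(\rho^{\,m}+2\sum_{j>m}\rho^{\,j}\Big)\theta(x)=(2k-1)\rho^{\,m}\,\theta(x).
\]
This proves \eqref{Edecay}.

For the last assertion, take $x=a=0$. By the proof of Theorem \ref{A}, there is a knot sequence with simple interior knots, and a point $\xi\in(0,t_{k+1})$, for which $\int_\xi^b|K(0,y)|\,dy$ is as close to $2k-1$ as we wish. Insert $d$ knots in $(0,\xi)$ one after another, each sufficiently close to $0$. By \eqref{Einsert}, each insertion multiplies this integral by a factor arbitrarily close to $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Since $K$ is symmetric, $P$ has the same norm on $L^1$ as on $L^\infty$. It has norm $1$ on $L^2$. So (1) follows from Theorem \ref{A} and the Riesz--Thorin theorem.

For (2), note that $\sigma^{(k)}\in\cS$. Integrating by parts $k$ times shows that $(F-\sigma)^{(k)}$ is orthogonal to $\cS$. This is the classical identity $\sigma^{(k)}=PF^{(k)}$. As $F^{(k)}$ is an arbitrary element of $L^\infty$, both claims follow from Theorem \ref{A}.

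For (3), let the period be $1$. We may assume that there is at least one knot, since otherwise the periodic splines are constant. We may also assume that no knot has multiplicity $k$, since otherwise we can cut the circle there and apply Theorem \ref{A}. Let $f$ be bounded and periodic, let $s$ be its projection, and put $e:=f-s$. Then $e$ is orthogonal on $\mathbb{R}$ to every compactly supported spline with the given knots, because the periodization of such a spline is a periodic spline.

For a large integer $N$, let $P_N$ be the projector on $[-N,N]$ whose interior knots are the given knots in $(-N,N)$. The function $e$ is orthogonal to all B-splines of this space except possibly the first $k$ and the last $k$. The first $k$ B-splines are linearly independent on the first knot interval, and the others vanish there; the same holds at the right end. Hence $P_Ne=P_Nw_N$ for some function $w_N$ supported on the first and last knot intervals. By periodicity, $w_N$ can be chosen with $\|w_N\|_\infty$ independent of $N$. Theorem \ref{C} and its mirror image now show that $P_Ne(x)\to0$ for each fixed $x$. Since $P_Ns=s$ on $[-N,N]$, we conclude that
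\[
|s(x)|=\lim_{N\to\infty}|P_Nf(x)|\leq(2k-1)\|f\|_\infty.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{dB68} C.~de Boor, \textit{On the convergence of odd-degree spline interpolation}, J. Approx. Theory \textbf{1} (1968), 452--463.

\bibitem{dB73} C.~de Boor, \textit{The quasi-interpolant as a tool in elementary polynomial spline theory}, in: Approximation Theory (G.~G.~Lorentz, ed.), Academic Press, New York, 1973, 269--276.

\bibitem{dB76} C.~de Boor, \textit{Total positivity of the spline collocation matrix}, Indiana Univ. Math. J. \textbf{25} (1976), 541--551.

\bibitem{dB81} C.~de Boor, \textit{On a max-norm bound for the least-squares spline approximant}, in: Approximation and Function Spaces (Gda\'nsk, 1979), North-Holland, Amsterdam, 1981, 163--175.

\bibitem{CY} P.~N.~Choudhury and S.~Yadav, \textit{Sign regular matrices and variation diminution: single-vector tests and characterizations, following Schoenberg, Gantmacher--Krein, and Motzkin}, Proc. Amer. Math. Soc. \textbf{153} (2025); arXiv preprint, July 2023.

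\bibitem{Ci63} Z.~Ciesielski, \textit{Properties of the orthonormal Franklin system}, Studia Math. \textbf{23} (1963), 141--157.

\bibitem{DDW75} J.~Douglas, Jr., T.~Dupont and L.~Wahlbin, \textit{Optimal $L_\infty$ error estimates for Galerkin approximations to solutions of two-point boundary value problems}, Math. Comp. \textbf{29} (1975), 475--483.

\bibitem{EZ60} S.~M.~Ermakov and V.~G.~Zolotukhin, \textit{Polynomial approximations and the Monte-Carlo method}, Theory Probab. Appl. \textbf{5} (1960), 428--431.

\bibitem{Fo06} S.~Foucart, \textit{On the value of the max-norm of the orthogonal projector onto splines with multiple knots}, J. Approx. Theory \textbf{140} (2006), 154--177.

\bibitem{Go14} M.~von Golitschek, \textit{On the $L_\infty$-norm of the orthogonal projector onto splines. A short proof of A.~Shadrin's theorem}, J. Approx. Theory \textbf{181} (2014), 30--42.

\bibitem{Ho81} K.~H\"ollig, \textit{$L_\infty$-boundedness of $L_2$-projections on splines for a geometric mesh}, J. Approx. Theory \textbf{33} (1981), 318--333.

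\bibitem{Ja41} C.~G.~J.~Jacobi, \textit{De formatione et proprietatibus determinantium}, J. Reine Angew. Math. \textbf{22} (1841), 285--318.

\bibitem{K68} S.~Karlin, \textit{Total Positivity}, Vol.~I, Stanford University Press, Stanford, 1968.

\bibitem{Os79} K.~I.~Oskolkov, \textit{The upper bound of the norms of orthogonal projections onto subspaces of polygonals}, Banach Center Publ. \textbf{4} (1979), 177--183.

\bibitem{Ost37} A.~Ostrowski, \textit{\"Uber die Determinanten mit \"uberwiegender Hauptdiagonale}, Comment. Math. Helv. \textbf{10} (1937), 69--96.

\bibitem{Pa17} M.~Passenbrunner, \textit{Orthogonal projectors onto spaces of periodic splines}, J. Complexity \textbf{42} (2017), 85--93.

\bibitem{PS14} M.~Passenbrunner and A.~Shadrin, \textit{On almost everywhere convergence of orthogonal spline projections with arbitrary knots}, J. Approx. Theory \textbf{180} (2014), 77--89.

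\bibitem{SW53} I.~J.~Schoenberg and A.~Whitney, \textit{On P\'olya frequency functions. III}, Trans. Amer. Math. Soc. \textbf{74} (1953), 246--259.

\bibitem{Sh01} A.~Yu.~Shadrin, \textit{The $L_\infty$-norm of the $L_2$-spline projector is bounded independently of the knot sequence: a proof of de Boor's conjecture}, Acta Math. \textbf{187} (2001), 59--137.

\end{thebibliography}

\end{document}
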